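# Smooth triangulations of subanalytic sets in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every locally closed subanalytic set has a triangulation whose realization map is $C^\infty$, including along the boundaries of the simplices. A given continuous subanalytic map can be made $C^\infty$ at the same time. For families of compact sets we bound all derivatives uniformly, which gives a Yomdin–Gromov parametrization whose charts form a triangulation. It follows that continuous maps into any subanalytic set can be approximated by $C^\infty$ maps into that set.

## 1. Introduction

### The problem and previous results

A subanalytic set $X$ has a triangulation $h:|K|\to X$ that is analytic on each open simplex [Hi]. At the boundaries of the simplices, the classical construction gives only continuity. A triangulation is *strict $C^p$* if $h$ is a $C^p$ embedding on each open simplex and extends to a $C^p$ map on a neighbourhood of $|K|$.

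- Ohmoto and Shiota [OS] obtained $C^1$ realizations and asked about the classes $C^k$, $2\le k\le\infty$, and $C^\omega$.
- Czapla and Pawłucki [CP] obtained strict $C^1$ triangulations.
- Pawłucki [P] obtained strict $C^p$ triangulations for each finite $p$, in every o-minimal structure.
- Fernando, Ghiloni and Pawłucki [FGP] recently reached $p=\infty$ for subanalytic sets in low dimensions.

To my knowledge, the case $p=\infty$ has remained open in general dimension. We settle it.

### Results

*Definable* means globally subanalytic, that is, definable in $\mathbb R_{\rm an}$, unless another structure is named. Complexes are locally finite, simplices are closed, and $\sigma^\circ$ is the relative interior of $\sigma$. A map on a subset of $\mathbb R^n$ is *smooth* if it extends to a $C^\infty$ map on an open neighbourhood.

**Theorem A.** *Let $K_0$ be a simplicial complex in $\mathbb R^n$ and $P=|K_0|$. Let $X\subset P$ be closed, let $f:X\to\mathbb R^m$ be continuous, and let $\mathcal E$ be a locally finite family of subsets of $P$. Assume that $X$, $f$ and the members of $\mathcal E$ are definable on each simplex of $K_0$. Then there are a subdivision $K$ of $K_0$ and a homeomorphism $h:P\to P$, preserving each simplex of $K_0$, such that:*

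1. *$h$ is smooth, and is a $C^\infty$ embedding on each open simplex of $K$;*
2. *$h^{-1}(X)$ and all $h^{-1}(E)$, $E\in\mathcal E$, are unions of open simplices of $K$;*
3. *$f\circ h$ is smooth on $h^{-1}(X)$;*
4. *on each simplex, $h$ is definable in $\mathbb R_{\rm an,exp}$.*

Any open subset of $\mathbb R^n$ can serve as $P$. So **every locally closed subanalytic set has a strict $C^\infty$ triangulation.** If $X$ is compact, we may first extend $f$ to $\mathbb R^n$ by the definable Tietze theorem and take $P=\mathbb R^n$. Then $h$ and $f\circ h$ have smooth extensions near $h^{-1}(X)$ that are themselves definable in $\mathbb R_{\rm an,exp}$.

**Theorem B.** *Let $(X_p)$ be a definable family of compact subsets of $[0,1]^n$. There are finitely many finite complexes and a constant $C$ with the following property. Each $X_p$ has a triangulation $h_p:|K|\to X_p$ by one of these complexes, such that $h_p$ is an analytic embedding on each open simplex and is smooth on each closed simplex, with*
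$$\|\partial^\alpha h_p\|\le \alpha!\,(C|\alpha|^2)^{|\alpha|}\qquad(\alpha\neq0)$$
*in fixed affine coordinates on each simplex.*

The Yomdin–Gromov lemma [Y, G] covers semialgebraic sets by boundedly many charts of bounded $C^r$ norm. Binyamini and Novikov [BN] obtained the bounds above for charts that cover $X_p$. In Theorem B the charts are injective and meet face to face.

**Corollary C.** *Let $X$ be a subanalytic subset of an open set $\Omega\subset\mathbb R^n$, not necessarily locally closed. Let $M$ be a smooth manifold, and let $g:M\to X$ and $\varepsilon:M\to(0,\infty)$ be continuous. There is a $C^\infty$ map $g':M\to\mathbb R^n$ with values in $X$, homotopic to $g$ in $X$, such that $\|g'-g\|<\varepsilon$.*

Baird and Ramras [BR] proved the homotopy statement for algebraic $X$ and closed $M$. Fernando and Ghiloni [FG] proved $C^\infty$ approximation for polyhedral targets and for proper maps into global analytic sets. For finite differentiability see [P], and for low dimensions see [FGP].

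Proposition D in §7 shows that the smooth realization cannot always be subanalytic, let alone analytic. So the answer to the Ohmoto–Shiota question is yes for $C^\infty$ if the exponential function is allowed. It is no for semialgebraic $C^\infty$ realizations and for $C^\omega$.

### Method

We follow the plan of Baird and Ramras: pass to a normal crossings model, then compose maps that squash normal directions, one stratum at a time. Both of their steps destroy injectivity, and we give an injective replacement for each.

Resolution of singularities is replaced by a *sectorial triangulation*, in which the given functions satisfy the same complex estimates as monomials in the barycentric coordinates. Constructing it is the main work (§§3–4). The squashing maps are replaced by infinitely flat homeomorphisms (§§5–6). The use of sectors and Cauchy estimates is adapted from [BN], and the broken lines in §4 come from Valette [V1].

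## 2. Preliminaries

We use the maximum norm $\|\cdot\|$, and $D(u,r)$ denotes the open complex polydisc. Besides standard subanalytic geometry [BM] and Whitney's extension theorem, we use four known results.

**(P) Preparation theorem** [Pa, LR]. Let $g:\mathbb R^m\times\mathbb R\to\mathbb R$ be definable. There is a finite partition of $\mathbb R^m$ into definable cells, and over each cell there are finitely many continuous definable functions $\zeta_1<\zeta_2<\cdots$, the *walls*, with the following property. On each open band cut out by the walls,
$$g(x,y)=a(x)\,w^{\gamma_0}\,U\big(c_1(x)w^{\gamma_1},\dots,c_N(x)w^{\gamma_N}\big),\qquad w=|y-\theta(x)|>0 .$$
Here $a$, the $c_i$ and the *centre* $\theta$ are definable, and $\gamma_i\in\mathbb Q$. The argument of $U$ stays in a compact set near which $U$ is analytic and nowhere zero.

The *data* of $g$ are the characteristic functions of the cells, the walls, and all the functions $a,c_i,\theta$, extended by zero. Since $U$ extends holomorphically near that compact set, there is $\eta\in(0,1)$ with this stability property:

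> **(S)** If $a,c_i,w$ are changed from their values at a point $(x,y)$ of the band by complex amounts of relative size at most $\eta$, the displayed expression remains holomorphic in these variables and has modulus at most $2|g(x,y)|$.

**(V) Regular systems of hypersurfaces** ([V1, Proposition 3.10]; [V2, Definition 4.2 and Theorem 4.4]). Let $Z\subset\mathbb R^n$ be definable with empty interior. There are unit vectors $\lambda_k$ and closed sets $E_1\subset\dots\subset E_b$, with boundaries $H_k$, such that $Z\subset\bigcup H_k$ and, for $k<b$,
$$E_k=\{z:\langle z,\lambda_k\rangle\le\xi_k(\pi_kz)\},\qquad E_{k+1}=\{z:\langle z,\lambda_k\rangle\le\xi_k'(\pi_kz)\}.$$
Here $\pi_k$ is the orthogonal projection onto $\lambda_k^\perp$, and $\xi_k\le\xi'_k$ are definable Lipschitz functions on $\lambda_k^\perp$. For a definable family $Z_p$, after a finite definable partition of the parameter space, the $E_k$ depend definably on $p$, while $b$, the $\lambda_k$ and the Lipschitz constants do not depend on $p$.

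**(H) Subanalytic Hauptvermutung** [SY]. Definably homeomorphic compact polyhedra are PL homeomorphic.

**(T) Two-constants theorem.** For each $\delta>0$ there is $\mu>0$ with the following property. If $\psi$ is holomorphic on the unit disc, $|\psi|\le1$, and $|\psi|\le\epsilon$ on an interval of length $\delta$ in $[-\frac12,\frac12]$, then $|\psi(v)|\le\epsilon^\mu$ for $|v|\le\frac12$.

### Sectorial functions

A real function $F$ is *$r$-steady at* $u\in\mathbb R^k$ if its restriction to $D(u,r)\cap\mathbb R^k$ extends holomorphically to $D(u,r)$ with $|F|\le2|F(u)|$. The Schwarz lemma then gives
$$|F(u')-F(u)|\le 3\,|F(u)|\,\|u'-u\|/r\qquad(u'\in D(u,r)).\tag{1}$$
Likewise, a bound $|F|\le C|F(u)|$ on $D(u,r)$ implies that $F$ is $r/(C+1)$-steady at $u$.

A function on $\mathbb R^k$ is *sectorial*, with *radius* $r$, if it is $r$-steady at every point. For a simplex $\sigma$ with vertices $v_0,\dots,v_d$, put
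$$e_\sigma:\mathbb R^{d+1}\to\sigma^\circ,\qquad e_\sigma(u)=\frac{\sum e^{u_i}v_i}{\sum e^{u_i}} .$$
A function $F$ on $\sigma^\circ$ is *sectorial* if $F\circ e_\sigma$ is.

The following facts are immediate from the definition and (1). In (b) and (c), the new radius depends only on the given radii.

- **(a)** A sectorial function is analytic, and is either identically zero or nowhere zero. A sectorial characteristic function is constant.
- **(b)** Products and quotients of sectorial functions are sectorial, as are sums of nonnegative ones. In particular, an affine function that is nonnegative on $\sigma$ is sectorial on $\sigma^\circ$.
- **(c)** If $F$ is sectorial on $\mathbb R^l$ and $g_1,\dots,g_l$ are positive and sectorial, then $F(\log g_1,\dots,\log g_l)$ is sectorial. Hence sectorial functions pull back to sectorial functions under any map $\tau^\circ\to\sigma^\circ$ whose barycentric coordinates are sectorial. This includes affine maps, so sectoriality survives subdivision.

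## 3. Holomorphic extension lemmas

**Lemma 1.** *For each definable $f:\mathbb R^n\to\mathbb R$, $n\ge1$, there are a nonempty closed nowhere dense definable set $Z$ and $c\in(0,1]$ such that $f$ is $c\operatorname{dist}(z,Z)$-steady at every $z\notin Z$.*

Enlarging $Z$ preserves the conclusion, so finitely many functions can share $Z$ and $c$. Compare the derivative estimates in [VV].

*Proof.* Use induction on $n$. Write $z=(x,y)$ and apply (P). Choose $Z'\subset\mathbb R^{n-1}$ and $c'$ that work for the data of $f$ and for the first partial derivatives of the centres, set equal to zero where undefined. For $n=1$ the data are constants, and we take $Z'=\emptyset$ and $c'=1$. Let $Z$ be the closure of the union of $Z'\times\mathbb R$ and the graphs of all walls and centres.

Let $z=(x,y)\notin Z$ and $d=\operatorname{dist}(z,Z)$. The characteristic functions of the cells are locally constant off $Z'$. So the open real cube of radius $d$ about $z$ lies in one band. Let $\theta$ be its centre. Then $w=|y-\theta(x)|\ge d$.

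Put $m_j=|\partial_j\theta(x)|$. Consider the segment through $x$ in the $j$th coordinate direction with half-length $c'd/6$. By (1), $\partial_j\theta$ has constant sign and modulus at least $m_j/2$ on it. But $\theta$ does not take the value $y$ there, because its graph lies in $Z$. Hence
$$w\ge c'd\,m_j/12 .$$

On $D(z,cd)$ with $c\le c'$, the function $y-\theta$ therefore changes by at most
$$cd+2cd\sum_j m_j\le c\,(1+24n/c')\,w .$$
By (1), $a$ and the $c_i$ change by relative amounts at most $3c/c'$. For small $c$, independent of $z$, (S) applies. ∎

The next lemma is a form of Bernstein's theorem on separate analyticity.

**Lemma 2.** *Let $J\subset[-\frac12,\frac12]$ be an interval of length $\delta$. Let $G:[-1,1]^k\times D(0,1)\to\mathbb C$ be bounded by $1$ and holomorphic in the last variable $v$. Suppose that for $v\in J$, the function $G(\cdot,v)$ extends holomorphically to $D(0,2)\subset\mathbb C^k$ with bound $1$. Then $G$ extends holomorphically to a polydisc $D(0,r')\subset\mathbb C^{k+1}$ with bound $C$, where $r'$ and $C$ depend only on $k$ and $\delta$.*

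*Proof.* By Vitali's theorem, $G$ is continuous. Let $c_\alpha(v)$, $\alpha\in\mathbb Z^k$, be the Fourier coefficients of $G(\cos\vartheta_1,\dots,\cos\vartheta_k,v)$. They are holomorphic in $v$, bounded by $1$, and even in each $\alpha_i$.

For $v\in J$, substitute $u_i=(z_i+z_i^{-1})/2$ with $\frac12\le|z_i|\le2$. Cauchy's estimate gives $|c_\alpha(v)|\le2^{-|\alpha|}$, where $|\alpha|=\sum|\alpha_i|$. By (T), $|c_\alpha(v)|\le2^{-\mu|\alpha|}$ for all $|v|\le\frac12$. For these $v$ and real $u$,
$$G(u,v)=\sum_\alpha c_\alpha(v)\prod_iT_{|\alpha_i|}(u_i),$$
where the $T_j$ are the Chebyshev polynomials. Their recurrence gives $|T_j(u)|\le(1+2|u|)^j$ on $\mathbb C$. So the series converges uniformly, with a bound depending only on $k$ and $\mu$, when $1+2\|u\|\le2^{\mu/2}$. ∎

The key point is that estimates in one variable suffice, once finitely many functions on the base are sectorial. In particular, the walls and centres need not become part of the triangulation. This matters because they may have no continuous extension to the boundary of their cell.

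**Lemma 3.** *Let $g:\mathbb R^m\times(0,\infty)\to\mathbb R$ be definable, and prepare its extension by zero using (P). Suppose that $v\mapsto g(x,e^v)$ is sectorial with a radius $r$ independent of $x$. Let $\varphi:\mathbb R^k\to\mathbb R^m$ be a map whose composition with each datum of $g$ is sectorial. Then*
$$G(u,v)=g(\varphi(u),e^v)$$
*is sectorial. Its radius depends only on $k,r,\eta$, the number of data, and the radii of their compositions with $\varphi$.*

*Proof.* By (a), $\varphi$ takes values in one cell. Let $\zeta_1,\dots,\zeta_\nu$ list all walls and centres over that cell, composed with $\varphi$. Fix $(u_0,v_0)$ and put $M=|G(u_0,v_0)|$. By (1), for real $u,v$ with $|v-v_0|\le r/6$,
$$\tfrac12|G(u,v_0)|\le|G(u,v)|\le2|G(u,v_0)|.\tag{2}$$

Divide $[v_0-r/6,v_0+r/6]$ into $\nu+1$ equal intervals. The interior of one of them contains none of the numbers $\log\zeta_i(u_0)$ with $\zeta_i(u_0)>0$. Let $J$ be its middle third, of length $\delta=r/(9\nu+9)$. For $v\in J$ and every $i$, we have $e^v\ne\zeta_i(u_0)$ and
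$$|e^v-\zeta_i(u_0)|\ge(1-e^{-\delta})\,|\zeta_i(u_0)|.$$

By this inequality and (1), there is $\rho>0$, independent of $(u_0,v_0)$, with the following property. For fixed $v\in J$, all the functions $e^v-\zeta_i$, $a\circ\varphi$ and $c_i\circ\varphi$ differ on $D(u_0,2\rho)$ from their values at $u_0$ by relative amounts at most $\eta$. In particular, for real $u$ in this polydisc, $(\varphi(u),e^v)$ stays in one band. By (S) and (2), $G(\cdot,v)$ extends to $D(u_0,2\rho)$ with bound $4M$.

For real $u\in D(u_0,2\rho)$, (2) now gives $|G(u,v_0)|\le8M$. So $G(u,\cdot)$ extends to $D(v_0,r)$ with bound $16M$. After rescaling, Lemma 2 extends $G$ to a polydisc of fixed radius about $(u_0,v_0)$ with bound $CM$. ∎

## 4. Sectorial triangulations

**Proposition 4.** *Let $A\subset\mathbb R^n$ be compact and definable. Let $\mathcal F$ be a finite set of definable functions on $\mathbb R^n$, not necessarily continuous. There are a finite complex $K$ in $\mathbb R^n$ and a definable homeomorphism $h:|K|\to A$ such that, for each $\tau\in K$:*

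- *$h$ is Lipschitz on $\tau$ and is an analytic immersion on $\tau^\circ$;*
- *$f\circ h$ is sectorial on $\tau^\circ$ for every $f\in\mathcal F$.*

*Suppose that $A$ and $\mathcal F$ depend definably on a parameter $p$, and that $\operatorname{diam}A_p$ is bounded. Then, after a finite definable partition of the parameter space, $h$ depends definably on $p$, while $K$, the Lipschitz constants and the radii do not depend on $p$.*

*Proof.* Use induction on $n$, the case $n=0$ being trivial. Add the coordinate functions and the characteristic function of $A$ to $\mathcal F$. Choose a closed ball $B\supset A$. Take $Z$ from Lemma 1 for $\mathcal F$, enlarge it to contain $\partial B$, and apply (V).

**Step 1: broken lines.** Put
$$S_k=E_{k+1}\setminus\operatorname{int}E_k,\qquad S=\bigcup_{k<b}S_k=E_b\setminus\operatorname{int}E_1 .$$
The open slab $\operatorname{int}E_{k+1}\setminus E_k$ misses every $H_j$, so it misses $Z$. The sets $\operatorname{int}E_1$ and $\mathbb R^n\setminus E_b$ are connected and unbounded, and they miss $\partial B$. Hence $B\subset S$.

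Let $p_1:\mathbb R^{n-1}\to H_1$ parametrize $H_1$ as a graph. Define $\delta_k\ge0$ and $p_{k+1}$ inductively by
$$p_{k+1}(x)=p_k(x)+\delta_k(x)\lambda_k\in H_{k+1}.$$
The projection $\pi_k$ is bi-Lipschitz from both $H_k$ and $H_{k+1}$ onto $\lambda_k^\perp$. So $p_k$ and $\pi_kp_k$ are bi-Lipschitz onto $H_k$ and $\lambda_k^\perp$ respectively, and $\delta_k$ is Lipschitz. The slab $S_k$ is the disjoint union of the segments $[p_k(x),p_{k+1}(x)]$.

Suppose that $z$ lies on the segments indexed by $(k,x)$ and $(l,x')$, with $k<l$. Then $z\in E_{k+1}\setminus\operatorname{int}E_l$, so $z$ lies on each of $H_{k+1},\dots,H_l$. It follows that $z=p_{k+1}(x)=\dots=p_l(x)$ and $z=p_l(x')$. Thus $x=x'$.

So $S$ is the disjoint union of the broken lines $\Gamma_x=[p_1(x),\dots,p_b(x)]$, and none of them intersects itself. Let $q:S\to\mathbb R^{n-1}$ send $\Gamma_x$ to $x$. On $S_k$ we have $q=(\pi_kp_k)^{-1}\pi_k$. Hence $q$ is continuous, and $A'=q(B)$ is compact and definable.

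**Step 2: estimates along the segments.** For $f\in\mathcal F$ and $y>0$, put
$$g_{f,k}(x,y)=f\Big(p_k(x)+\frac y{1+y}\,\delta_k(x)\lambda_k\Big).$$
We claim that $v\mapsto g_{f,k}(x,e^v)$ is sectorial, uniformly in $x$. If $\delta_k(x)=0$, it is constant.

Otherwise put $s(v)=e^v/(1+e^v)$ and $z=p_k(x)+s\delta_k(x)\lambda_k$. The open slab is the set where the two Lipschitz functions $\langle\cdot,\lambda_k\rangle-\xi_k\pi_k$ and $\xi'_k\pi_k-\langle\cdot,\lambda_k\rangle$ are positive. At $z$ they equal $s\delta_k(x)$ and $(1-s)\delta_k(x)$. Therefore
$$\operatorname{dist}(z,Z)\ge c_1\min(s,1-s)\,\delta_k(x)$$
for a constant $c_1>0$. Both $s$ and $1-s$ are sectorial in $v$. So (1) gives
$$|s(v')-s(v)|\le C|v'-v|\min(s,1-s)$$
for complex $v'$ within a fixed distance of $v$. The claim follows from Lemma 1.

**Step 3: the triangulation.** Apply the induction hypothesis to $A'$ and to the following functions: the $\delta_k$, the $f\circ p_k$, and the data of all the $g_{f,k}$. This gives $h':|K'|\to A'$.

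By (a) and continuity, the zero set of each $\delta_k\circ h'$ is a subcomplex. After a barycentric subdivision it is a full subcomplex. Let $\ell_k$ be affine on each simplex of $K'$, equal to $0$ at the vertices of this subcomplex and to $1$ at the other vertices. Then $\ell_k$ and $\delta_k\circ h'$ have the same zeros.

Put $L_k=\ell_1+\dots+\ell_{k-1}$ and $Q=\{(x,y):x\in|K'|,\ 0\le y\le L_b(x)\}$. Define
$$h\big(x,L_k(x)+s\ell_k(x)\big)=p_k(h'x)+s\,\delta_k(h'x)\,\lambda_k\qquad(0\le s\le1).\tag{3}$$
By Step 1, this is a well-defined definable bijection from $Q$ onto $\bigcup_{x\in A'}\Gamma_x\supset B$. It is continuous because $Q$ is a quotient of finitely many copies of the compact space $|K'|\times[0,1]$. So it is a homeomorphism.

Triangulate $Q$ so that, for every $\sigma\in K'$ and every $k$, the polytopes
$$\{x\in\sigma,\ y=L_k(x)\},\qquad\{x\in\sigma,\ L_k(x)\le y\le L_{k+1}(x)\}$$
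are subcomplexes. Each open simplex $\tau^\circ$ then lies in a graph $y=L_k$ or in a band $L_k<y<L_{k+1}$, over some $\sigma^\circ$.

**Step 4: sectoriality and immersion.** In the graph case, $f\circ h(x,y)=f(p_k(h'x))$ is sectorial on $\tau^\circ$ by (c).

In the band case, $G(u,v)=g_{f,k}(h'(e_\sigma(u)),e^v)$ is sectorial by Step 2 and Lemma 3. If $t_0,\dots,t_d$ are the barycentric coordinates of $\sigma$, then
$$f\circ h(x,y)=G\Big(\log t_0(x),\dots,\log t_d(x),\ \log\frac{y-L_k(x)}{L_{k+1}(x)-y}\Big).$$
The functions $t_i(x)$, $y-L_k(x)$ and $L_{k+1}(x)-y$ are affine and positive on $\tau^\circ$. So $f\circ h$ is sectorial by (b) and (c).

In particular, $h$ is analytic on each open simplex, and $h^{-1}(A)$ is a subcomplex. Call it $K$.

The analytic maps $p_kh'$ and $\pi_kp_kh'$ are immersions on $\sigma^\circ$, since each is an immersion followed by a bi-Lipschitz map. On a band, $\partial_sh=\delta_k(h'x)\lambda_k$ is a nonzero vector in $\ker\pi_k$. So $h$ is an immersion on $\tau^\circ$ in both cases.

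**Step 5: the Lipschitz bound.** The graph case is clear. Suppose that $\tau\in K$ and that $\tau^\circ$ lies in the $k$th band over $\sigma^\circ$. Write $\delta=\delta_k\circ h'$. The image of this band is connected, meets $B$ and misses $\partial B$. Hence $\delta$ is bounded on $\sigma$ by the diameter of $B$.

It follows that $\delta\le C\ell_k$ on $\sigma$. Indeed, either $\ell_k\equiv1$ there, or the Lipschitz function $\delta$ vanishes on the nonempty face $\{\ell_k=0\}$. With $s=(y-L_k)/\ell_k$, the differential
$$d(s\delta)=s\,d\delta+\frac{\delta}{\ell_k}\,(dy-dL_k-s\,d\ell_k)$$
is therefore bounded. By (3), $h$ is Lipschitz on $\tau$.

**Step 6: parameters.** Choose $B_p$ definably, with fixed radius. In every use of (P), include $p$ among the base variables. Then $\eta$ and the number of data do not depend on $p$. So the proof of Lemma 1 gives a definable family $Z_p$ and a constant $c$ independent of $p$. By (V), the constants in Steps 1 and 2 are uniform on each piece of a finite partition.

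The connected set $A'_p$ is the union of the $b-1$ sets $q(B_p\cap S_k)$, each of bounded diameter. So its diameter is bounded, and the uniform induction hypothesis applies. Partition further so that the $\ell_k$, and then the subcomplex $K$, do not depend on $p$. The radii and constants in Steps 4 and 5 depend only on quantities already shown to be uniform. ∎

**Proposition 5.** *Let $K_0$ be a complex. For each $\sigma\in K_0$, let $\mathcal F_\sigma$ be a finite set of definable functions on $\sigma$. There are a subdivision $K$ and a homeomorphism $h$ of $|K_0|$ such that:*

- *$h$ preserves each simplex of $K_0$ and is definable on it;*
- *$h$ is an analytic immersion on each open simplex $\tau^\circ$ of $K$;*
- *$f\circ h$ is sectorial on $\tau^\circ$ whenever $\tau\subset\sigma$ and $f\in\mathcal F_\sigma$.*

*Proof.* First let $K_0$ be finite. Apply Proposition 4 to the given functions, extended by zero, and to the characteristic functions of the simplices. This gives $h^*:|L|\to|K_0|$.

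By (H), each subpolyhedron $(h^*)^{-1}(\sigma)$ is a PL ball, with boundary $(h^*)^{-1}(\partial\sigma)$. A PL homeomorphism between the boundaries of PL balls extends to the balls. So induction on skeleta gives a PL homeomorphism $g:|K_0|\to|L|$ with $g(\sigma)=(h^*)^{-1}(\sigma)$. Choose a subdivision $K$ such that $g$ maps each simplex affinely into a simplex of $L$. By (c), $h=h^*g$ works.

In general, list the simplices of $K_0$ as $\sigma_1,\sigma_2,\dots$. Starting from $(K_0,\mathrm{id})$, we construct pairs $(K_j,h_j)$ with the first two properties, and with the third for $\sigma_1,\dots,\sigma_j$.

Let $L\subset K_{j-1}$ be the subcomplex subdividing $\sigma_j$. Apply the finite case to $L$, using its barycentric coordinates and the functions $f\circ h_{j-1}$, $f\in\mathcal F_{\sigma_j}$. We get a subdivision $L'$ and a homeomorphism $g$.

Since $\sigma_j$ is convex, each simplex of $K_{j-1}$ is a join $\alpha*\beta$ with $\alpha\in L$ and $\beta\cap\sigma_j=\emptyset$. Either factor may be empty. Extend $g$ by
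$$g\big((1-s)a+sb\big)=(1-s)g(a)+sb\qquad(a\in\alpha,\ b\in\beta).$$
Let $K_j$ consist of the joins $\alpha'*\beta$ with $\alpha'\in L'$ and $\alpha'\subset\alpha$.

The extension maps each open simplex of $K_j$ into an open simplex of $K_{j-1}$ by an analytic immersion. Its barycentric coordinates are sectorial by (b) and (c). So $h_j=h_{j-1}g$ keeps the properties already obtained and acquires the third one for $\sigma_j$.

Step $j$ changes nothing on the simplices of $K_0$ that miss $\sigma_j$. By local finiteness, the sequence stabilizes on each simplex. Its limit is the required pair. ∎

## 5. Flattening within each simplex

On any complex, define
$$\Phi\Big(\sum t_iv_i\Big)=\frac{\sum e^{-1/t_i}\,v_i}{\sum e^{-1/t_i}},\qquad e^{-1/0}=0 .$$
This map is continuous and preserves each open simplex.

It is bijective on each open simplex. Indeed, given positive barycentric coordinates $s_i$, a preimage must have $t_i=1/(\kappa-\log s_i)$ for some $\kappa>\max\log s_i$, and exactly one $\kappa$ gives $\sum t_i=1$.

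If a tangent vector $\xi$ lies in $\ker d\Phi$, then $\xi_i/t_i^2$ is independent of $i$. Since $\sum\xi_i=0$, this forces $\xi=0$. Thus $\Phi$ is a homeomorphism, and an analytic diffeomorphism of each open simplex.

**Lemma 6.** *Let $F:\sigma\to\mathbb R$ be Hölder continuous, and sectorial on $\sigma^\circ$. Then $F\circ\Phi$ is smooth on $\sigma$, and*
$$|\partial^\alpha(F\circ\Phi)|\le\alpha!\,(C|\alpha|^2)^{|\alpha|}\qquad(\alpha\ne0).$$
*The constant $C$ depends only on $\sigma$, $\sup|F|$, the radius, and the Hölder exponent and constant.*

*Proof.* Let $d=\dim\sigma\ge1$, let $r\le1$ be a radius, and let $\gamma$ be the Hölder exponent. Put $\hat F=F\circ e_\sigma$. On $\sigma^\circ$, the function $F\circ\Phi$ is the restriction to $\sum t_j=1$ of
$$\tilde F(t)=\hat F(-1/t_0,\dots,-1/t_d).$$

Fix such a point $t$ and a nonzero $\alpha\in\mathbb N^{d+1}$. Put $u_j=-1/t_j$. Among the indices with $\alpha_i>0$, choose $i$ with $t_i$ smallest. The function
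$$\Delta(w)=\hat F(w)-\hat F(w_0,\dots,w_{i-1},u_i,w_{i+1},\dots,w_d)$$
is holomorphic on $D(u,r)$ and bounded by $4\sup|F|$.

For real $w$, its two terms evaluate $F$ at two points on the same segment from $v_i$ to the opposite face. Since $\max_ju_j\ge-(d+1)$, both points have $i$th barycentric coordinate at most $e^{d+3}e^{-1/t_i}$. So $|\Delta(w)|\le C_1e^{-\gamma/t_i}$ for real $w$. Applying (T) in each variable in turn gives
$$|\Delta|\le C_2e^{-\gamma'/t_i}\quad\text{on }D(u,r/2),$$
with $\gamma'>0$ depending only on $\gamma$ and $d$.

Let each $t_j$ with $\alpha_j>0$ vary in the complex disc of radius $rt_i^2/4$. Then $-1/t_j$ moves by at most $r/3$. The second term of $\Delta$ does not depend on the $i$th variable, so $\partial^\alpha$ annihilates it. Cauchy's estimate gives
$$|\partial^\alpha\tilde F(t)|\le C_2\,\alpha!\,(4/r)^{|\alpha|}\,t_i^{-2|\alpha|}e^{-\gamma'/t_i}\le C_2\,\alpha!\,(4/r)^{|\alpha|}\,(2|\alpha|/\gamma')^{2|\alpha|}.$$

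Passing to affine coordinates on $\sigma$ changes only the constant in the asserted bound. All derivatives of $F\circ\Phi$ are thus bounded on the convex set $\sigma^\circ$. They extend continuously to $\sigma$, and Whitney's theorem gives a smooth extension. ∎

**Proof of Theorem B.** Apply the uniform part of Proposition 4 to $X_p$ and the coordinate functions, and precompose with $\Phi$. Lemma 6 applies to each coordinate on each simplex, with Hölder exponent $1$ and uniform constants. ∎

## 6. Flattening across simplices

It remains to make the derivatives on adjacent simplices agree. We use the Baird–Ramras composition of tubular squashing maps, with a flat positive cutoff in place of one that vanishes near zero. Flatness along simplices also plays a role, to finite order, in [P].

Let $M$ be an open subset of $\mathbb R^N$, or the sphere $S^N$. Let $K$ be a complex of straight, respectively spherical, simplices that is locally finite in $M$.

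Call a smooth map $\Psi:M\to M$ *admissible* if it restricts to a diffeomorphism of each open simplex. Say that $\Psi$ *flattens at* $z\in\sigma^\circ$ if $g\circ\Psi$ has zero Taylor series at $z$ for every smooth germ $g$ at $\Psi(z)$ that vanishes on $\sigma$. It suffices to test this on the linear equations of $\sigma$, since they generate these germs. For admissible maps $\Theta$ and $R$, the definition gives:

> **(∗)** $\Theta\circ R$ flattens at $z$ if $R$ flattens at $z$, or if $\Theta$ flattens at $R(z)$.

**Lemma 7.** *There is a smooth family of admissible maps $\Psi_s$, $s\in[0,1]$, such that $\Psi_0=\mathrm{id}$ and $\Psi_1$ flattens at every point of $|K|$. The family is locally definable in $\mathbb R_{\exp}$.*

*Proof.* Use induction on $N$. Every admissible map flattens on open $N$-simplices, which settles $N=0$.

*Local construction.* Let $\tau\in K$ have dimension $k<N$, and let $Y\subset\tau^\circ$ be compact. Take affine coordinates $(x,y)\in\mathbb R^k\times\mathbb R^{N-k}$ with $\tau\subset\{y=0\}$. On the sphere, first project centrally from an open hemisphere containing $\tau$. Choose a smooth function $\chi:\mathbb R^k\to[0,1]$, equal to $1$ near $Y$, with compact support $T\subset\tau^\circ$.

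Write $y=r\omega$ in Euclidean polar coordinates. For small $\epsilon$, the box $T\times\{r\le\epsilon\}$ lies in $M$ and meets only simplices $\sigma\supset\tau$. Within the box, each such $\sigma$ is the product of $T$ with a simplicial cone. These cones cut out a finite complex in $S^{N-k-1}$. Let $\Psi'_s$ be the family given for it by induction.

Choose smooth functions with values in $[0,1]$ as follows:

- $m(r)$ is nondecreasing, flat at $0$, positive for $r>0$, and equal to $1$ for $r\ge\epsilon/2$;
- $\beta(r)=1$ near $0$, and $\beta(r)=0$ for $r\ge\epsilon/2$;
- $a(0)=0$, and $a=1$ on $[\frac13,1]$;
- $b=0$ on $[0,\frac23]$, and $b(1)=1$.

With $\kappa=s\chi(x)$, put
$$R_s(x,r\omega)=\Big(x,\ r\big[1-a(\kappa)+a(\kappa)m(r)\big]\,\Psi'_{b(\kappa)\beta(r)}(\omega)\Big).$$
This is the identity outside the box and when $s=0$.

The family is smooth along $r=0$. Where $\kappa<\frac23$, the second component is $[1-a+a\,m(r)]\,y$. Where $\kappa>\frac13$, it is the flat function $r\,m(r)$ times a smooth function of $(s,x,r,\omega)$.

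Each $R_s$ is admissible. It fixes $\tau$ pointwise. Off $\tau$ it is triangular in $(x,r,\omega)$, its radial part is a diffeomorphism of $(0,\epsilon]$, and its angular part is admissible.

The equations of a simplex $\sigma\supset\tau$ are linear forms $\ell(y)$. Near $Y$ we have
$$\ell\circ R_1=r\,m(r)\,\ell(\Psi'_1(\omega)).$$
This is flat along $r=0$. By induction it is also flat at the points of $\sigma^\circ$ with $r>0$. So $R_1$ flattens at all points of $|K|$ near $Y$.

*Composition.* Suppose that $\Theta_s$ is a family of admissible maps with $\Theta_0=\mathrm{id}$, and that $\Theta_1$ flattens on $|K|\cap W$, where $W$ is an open neighbourhood of the $(k-1)$-skeleton. For $k=0$, start with $\Theta_s=\mathrm{id}$ and $W=\emptyset$.

Apply the local construction to every $k$-simplex $\tau$, with $Y=\tau\setminus W$. Take the boxes pairwise disjoint and locally finite, so that the maps combine into one family $R_s$. This family fixes the $k$-skeleton pointwise.

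By (∗), $\Theta_1R_1$ flattens at the points of $|K|$ that lie in $R_1^{-1}(W)$ or near one of the sets $Y$. These include a neighbourhood of the $k$-skeleton in $|K|$. Replace $\Theta_s$ by $\Theta_sR_s$, and continue up to $k=N-1$.

All cutoffs can be built from polynomials and $e^{-1/t}$, and only finitely many are involved on any compact set. This gives the definability. ∎

**Proof of Theorem A.** Apply Proposition 5 to the coordinate functions, the components of $f$ extended by zero, and the characteristic functions of $X$ and of the members of $\mathcal E$. Only finitely many of these are nonzero on each simplex. Call the result $(K,h_1)$. Choose an open set $M\supset P$ in which $K$ is locally finite, take $\Psi=\Psi_1$ from Lemma 7, and put
$$h=h_1\circ\Phi\circ\Psi .$$

The maps $\Phi$ and $\Psi$ are homeomorphisms of $P$ that restrict to diffeomorphisms of each open simplex of $K$. This gives assertions 2 and 4 and the embedding property. It also shows that $h^{-1}(X)=h_1^{-1}(X)$, which is a subcomplex because it is closed.

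Let $F$ be a component of $h_1$ on $P$, or a component of $f\circ h_1$ on that subcomplex. On each simplex, $F$ is continuous and definable, hence Hölder by the Łojasiewicz inequality. By Lemma 6, $F\circ\Phi$ agrees on each simplex $\sigma$ with a function $g_\sigma\in C^\infty(\mathbb R^n)$.

If $z\in\tau^\circ$ and $\tau\subset\sigma$, then $g_\sigma-g_\tau$ vanishes on $\tau$. So $g_\sigma\circ\Psi$ and $g_\tau\circ\Psi$ have the same Taylor series at $z$. These series therefore define a single field of jets on the domain of $F$, and it is a Whitney field on each simplex.

Compact polyhedra are regularly situated, so Whitney fields on them that agree on the intersection glue [M, Ch. I, §5]. Whitney's extension theorem now shows that $F\circ\Phi\circ\Psi$ is smooth. This proves assertions 1 and 3. ∎

## 7. Approximation and sharpness

**Proof of Corollary C.** Theorem A, with $P=\Omega$ and $\mathcal E=\{X\}$, gives a smooth homeomorphism $h$ of $\Omega$ such that $Y=h^{-1}(X)$ is a union of open simplices of a complex $K$. Let $K'$ be its barycentric subdivision.

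For each $\tau\in K'$, the set $Y\cap\tau$ is convex. Indeed, the vertices of $\tau$ are the barycentres of a chain $\sigma_0\subset\dots\subset\sigma_d$. A point of $\tau$ lies in $\sigma_j^\circ$, where $j$ is the last index at which its barycentric coordinate is nonzero. For a proper convex combination of two points, this index is the larger of their two indices.

Put $u=h^{-1}g$. Choose a continuous function $\delta>0$ on $M$ such that $v\in\Omega$ and $\|v-u(x)\|<\delta(x)$ imply $\|h(v)-g(x)\|<\varepsilon(x)$. For $a\in M$, let $W_a$ be the open neighbourhood of $a$ consisting of the points $x$ such that:

- $\|u(x)-u(a)\|<\delta(x)$;
- every barycentric coordinate of $K'$ that is positive at $u(a)$ is positive at $u(x)$.

Take a smooth partition of unity $(\varphi_a)$ subordinate to $(W_a)$, and set $u'=\sum\varphi_a\,u(a)$. Fix $x$, and let $\tau$ be the smallest simplex of $K'$ containing $u(x)$. Then $u(x)$ and all $u(a)$ with $\varphi_a(x)>0$ lie in $Y\cap\tau$. So the segment from $u(x)$ to $u'(x)$ lies in $Y$, and $\|u'-u\|<\delta$. Take $g'=h\circ u'$. ∎

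Finally, we show that Theorem A must leave the subanalytic category.

**Proposition D.** *The cone $X=\{x^4+y^4=z^4,\ 0\le z\le1\}$ has no triangulation that is both $C^\infty$ and subanalytic on each closed simplex. In particular, it has none that is real analytic on each closed simplex.*

*Proof.* Suppose that $h$ is such a triangulation. Let $\sigma$ be a simplex of dimension $1$ or $2$ containing $h^{-1}(0)$, with affine coordinates $u$ centred at that point. The Łojasiewicz inequality gives $\|h(u)\|\ge c_0\|u\|^N$ on $\sigma$, for some $c_0>0$ and $N\in\mathbb N$. So the Taylor series of $h|_\sigma$ is nonzero. Write it as $g\cdot(a,b,c)$, where $a,b,c\in\mathbb R[[u]]$ have no common factor. Then $a^4+b^4=c^4$.

We claim that $v=(a,b,c)(0)\neq0$. This is clear in one variable. In two variables, if $v=0$, the ideal $(a,b,c)\subset\mathbb C[[u]]$ has an isolated base point. Resolve it by a minimal sequence of point blow-ups. Then $[a:b:c]$ maps the last exceptional $\mathbb P^1$ nonconstantly to the Fermat quartic. This is impossible, since the quartic has genus $3$.

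Let $g_N$ be the truncation of $g$ at degree $N$. Taylor's formula gives
$$h(u)=g_N(u)\big(v+O(\|u\|)\big)+O(\|u\|^{N+1}).$$
Together with the lower bound on $\|h\|$, this shows that the line $\mathbb Rh(u)$ tends to $\mathbb Rv$ as $u\to0$ in $\sigma$.

Finitely many such simplices cover a neighbourhood of $h^{-1}(0)$. So $X$ would have only finitely many limiting directions at $0$. But it contains segments from $0$ in infinitely many directions. ∎
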